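\documentclass[12pt]{article}

\usepackage{amsmath}
\usepackage{theorem}
\usepackage{amssymb}
\usepackage{a4wide}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}

\newenvironment{pf}{\noindent{\bf Proof.}}{\hbox{}\hfill $\Box$\medskip}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\Gr}{\operatorname{Gr}}

\begin{document}

\title{Nilpotent Lie algebras and $p$-groups with small abelian subalgebras
and subgroups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that a nilpotent Lie algebra whose abelian ideals have dimension at
most $a$ has an ideal of class at most $2$ and codimension $O(a\log a)$. From
this we determine, for all large $a$, the maximal dimension of a complex
nilpotent Lie algebra without abelian subalgebras of dimension $a+1$. It is
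$a+\lfloor (a^2+4)/8\rfloor$. Consequently every complex Lie algebra of
dimension $n$ has an abelian subalgebra of dimension at least
$\sqrt{8n}-O(1)$, which is best possible. We also show that a group of order
$p^n$ has an abelian normal subgroup of order at least
$p^{2\sqrt n-O(\log n)}$. The classical bound of Miller and Burnside has
$\sqrt{2n}$ in the exponent.
\end{abstract}

\section{Introduction}

How large an abelian subgroup must a group of order $p^n$ contain? A classical
argument of G.~A. Miller and W. Burnside gives an abelian normal subgroup of
order $p^a$ with $n\leq a(a+1)/2$ (see \cite{huppert}, III.7.3), so that $a$ is
at least about $\sqrt{2n}$. The same argument applies to nilpotent Lie
algebras. In the other direction, A.~Yu. Ol'shanskii (\cite{olsh}) found groups
of class $2$ in which no abelian subgroup has order above $p^{\sqrt{8n}}$.
J. Buhler, R. Gupta and J. Harris (\cite{bgh}) solved the underlying problem on
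skew-symmetric forms over algebraically closed fields.

For a Lie algebra $L$ let $\alpha(L)$ be the maximal dimension of an abelian
subalgebra. M.~V. Milentyeva (\cite{mil1}, \cite{mil2}) studied the maximal
dimension of a Lie algebra with $\alpha(L)\leq a$. Over $\C$ she determined it
for algebras of class $2$, where for large $a$ it equals
$$m(a)=a+\Big\lfloor \frac{a^2+4}{8}\Big\rfloor .$$
Without a restriction on the class, her lower and upper bounds have leading
terms $a^2/8$ and $a^2/2$. To our knowledge neither leading term has been
improved since, for Lie algebras or for $p$-groups. Here we close the gap for
complex Lie algebras, and narrow it for $p$-groups.

Our approach has points in common with the method of T. Skjelbred and T. Sund
(\cite{skjelsund}), in the form developed by W.~A. de Graaf (\cite{degraaf}).
There a nilpotent Lie algebra is viewed as a central extension. Its centre is
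read from the radical of the cocycle, its central components from linear
dependencies among the components of the cocycle, and isomorphisms from the
action of the automorphism group on cocycles. We use three similar devices for
estimates instead of classification. The first, combined with an argument of
J.~G. Thompson, lets us halve the class at a small cost in dimension. The second
measures how far an algebra of class $2$ is from being extremal. The third, in
infinitesimal form, shows that a nearly extremal algebra of class $2$ leaves no
room for an algebra of higher class around it.

We prove the following two theorems. All logarithms are to the base $2$.

\begin{thm}\label{thmA}
Let $F$ be algebraically closed of characteristic $0$. There are absolute
constants $a_0$, $n_0$ with the following properties.
\begin{enumerate}
\item For $a\geq a_0$, the maximal dimension of a nilpotent Lie algebra $L$
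over $F$ with $\alpha(L)\leq a$ is $m(a)$. Every $L$ that attains it has
class $2$.
\item For $n\geq n_0$, every $n$-dimensional Lie algebra $L$ over $F$ has
$\alpha(L)\geq\sqrt{8n}-36$, and some nilpotent one has
$\alpha(L)\leq\sqrt{8n}$.
\end{enumerate}
\end{thm}

\begin{thm}\label{thmB}
Let $n\geq 1$ and $b=2\sqrt n-\log n-8$. Every group of order $p^n$ has an
abelian normal subgroup of order at least $p^b$. Every nilpotent Lie algebra of
dimension $n$, over any field, has an abelian ideal of dimension at least $b$.
\end{thm}

For Lie algebras the coefficient $2$ in Theorem \ref{thmB} is optimal: it is
attained over a rational function field. For $p$-groups we do not determine the
optimal coefficient, which now lies between $2$ and $\sqrt8$.

Section \ref{sec_ext} recalls what we need about central extensions. In Section
\ref{sec_class} we lower the class, and Section \ref{sec_any} deduces Theorem
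\ref{thmB}. Section \ref{sec_comp} treats class $2$, and Section
\ref{sec_facts} collects some linear algebra. The two parts of Theorem
\ref{thmA} are proved in Sections \ref{sec_extremal} and \ref{sec_general}.
The function field example is in Section \ref{sec_exa}, and Section
\ref{sec_comm} has some closing comments.

\section{Central extensions}\label{sec_ext}

All Lie algebras are finite-dimensional, over a field $F$. We write $C(L)$ for
the centre of $L$, and $L^1=L$, $L^{j+1}=[L,L^j]$. Skew-symmetric means
alternating.

A skew-symmetric bilinear map $\theta:V\times V\to Z$ is a cocycle on the
abelian Lie algebra $V$. It defines the central extension $V_\theta=V\oplus Z$,
with $[x+z,y+z']=\theta(x,y)$. For a subspace $U\subset V$ put
$$U^\perp=\{x\in V\mid \theta(x,U)=0\},$$
and call $U$ {\em isotropic} if $U\subset U^\perp$. The maximal abelian
subalgebras of $V_\theta$ are the spaces $U\oplus Z$ with $U$ maximal
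isotropic. The {\em breadth} of $x\in V$ is $\dim\theta(x,V)$.

Every Lie algebra $H$ of class at most $2$ has this form, with $Z=C(H)$,
$V=H/Z$ and $V^\perp=0$. A {\em central component} of $H$ is an abelian direct
summand. The maximal dimension of one is $\dim C(H)-\dim H^2$, which is the
number of independent linear relations among the components of $\theta$
(cf.\ \cite{degraaf}, Sections 3 and 5).

If $H$ is an ideal of a Lie algebra $L$, then $L$ acts on $V$ and on $Z$. By the
Jacobi identity this action fixes the cocycle:
\begin{equation}\label{eq_inv}
D\theta(x,y)=\theta(Dx,y)+\theta(x,Dy)\quad\text{for $D\in L$ and $x,y\in V$.}
\end{equation}

\section{Lowering the class}\label{sec_class}

In this section and the next, $L$ is either a nilpotent Lie algebra over an
arbitrary field, or a finite $p$-group. In the second case ``ideal'' means
normal subgroup, $\dim$ means $\log_p$ of the order, sums are products, and
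brackets are group commutators.

The next lemma is a variant of an argument of Thompson (see \cite{huppert},
III.12.3), which was extended to higher terms of the lower central series by
J. Gonz\'alez-S\'anchez and B. Klopsch (\cite{gsk}). We include the proof, as
we need ideals of $L$ and a refinement involving the centre.

\begin{lem}\label{lem_lower}
Let $N$ be an ideal of $L$, let $j\geq 2$, and let $C\subset C(L)$ be an ideal.
Then $N$ contains an ideal $H$ of $L$, of class at most $j$, with
$\dim N/H\leq\dim (N^j+C)/C$.
\end{lem}

\begin{pf}
We use induction on $\dim N$. If $N^{j+1}=0$ we take $H=N$. Otherwise choose an
ideal $R$ of $L$ of codimension $1$ in $N^{j+1}$. Then $N/R$ is a central
extension of $N/N^{j+1}$, and the bracket gives a nonzero bilinear map
$$N\times N^j\longrightarrow N^{j+1}/R.$$
Let $K\subset N$ and $I\subset N^j$ be its two radicals. They are ideals of
$L$, and
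$$\dim N/K=\dim N^j/I\geq 1.$$
By the Jacobi identity (for groups, the three subgroups lemma) and induction on
$j$, we have $[N,K^j]\subset[N,K,\ldots,K]$, with $j$ copies of $K$. The right
hand side lies in $[N^j,K]\subset R$. Hence $K^j\subset I$. Also
$N^j\cap C\subset I$, so
$$\dim (N^j+C)-\dim (K^j+C)\geq\dim N^j/I=\dim N/K.$$
Now apply the induction hypothesis to $K$.
\end{pf}

\begin{thm}\label{thm_red}
Suppose that $L\neq 0$ and that the abelian ideals of $L$ have dimension at most
$a$. Then $L$ has an ideal of class at most $2$ and codimension at most
$a\log(4a)$.
\end{thm}

\begin{pf}
Let $N$ be an ideal of class $c\geq 3$, and set $j=\lfloor c/2\rfloor+1$. Then
$N^j$ is an abelian ideal of $L$, because $2j>c$. So
$$a\geq\dim N^j\geq c-j+1\geq c/2 .$$
By Lemma \ref{lem_lower} with $C=0$, there is an ideal of $L$ of codimension at
most $a$ in $N$, whose class $c'$ satisfies $c'-2\leq (c-2)/2$. We start with
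$N=L$ and repeat. As $c\leq 2a$, the class is at most $2$ after no more than
$1+\log(2a)$ steps.
\end{pf}

\section{Arbitrary fields and $p$-groups}\label{sec_any}

Here we prove Theorem \ref{thmB}. Let $n=\dim L$, and let $a$ be the maximal
dimension of an abelian ideal of $L$. Take an ideal $H$ as in Theorem
\ref{thm_red}, and set $Z=C(H)$. Let $A$ be maximal among the abelian ideals of
$L$ with $Z\subset A\subset H$.

The centraliser of $A$ in $H$ is an ideal of $L$. If it were bigger than $A$,
it would contain an ideal of $L$ in which $A$ has codimension $1$, and that
ideal would be abelian. So the centraliser is $A$, and the bracket embeds $H/A$
in $\Hom(A/Z,Z)$. Hence
$$\dim H\leq\dim A+(\dim A/Z)(\dim Z)\leq a+a^2/4,$$
and therefore
$$n\leq a^2/4+a\log a+3a.$$
It follows that $4n\leq(a+2\log a+6)^2$. We may assume that $a\leq 2\sqrt n$.
Then $2\log a\leq 2+\log n$, and we get $a\geq 2\sqrt n-\log n-8$.

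\section{Class two and central components}\label{sec_comp}

From here until Section \ref{sec_general} the field $F$ is algebraically closed
of characteristic $0$. We use the main theorem of \cite{bgh}.

\begin{thm}[Buhler, Gupta, Harris]\label{thm_bgh}
Let $e\geq 2$ and $\dim V=v$. Every skew-symmetric bilinear map
$\theta:V\times V\to F^e$ has an isotropic subspace of dimension
$\lfloor(2v+e)/(e+2)\rfloor$. For suitable $\theta$ there is none of larger
dimension.
\end{thm}

Suppose that the values of $\theta$ lie in a space of dimension $e\geq 0$, and
that its isotropic subspaces have dimension at most $k$. Adding zero components
if $e<2$, we obtain
\begin{equation}\label{eq_bgh}
v\leq k+\Big\lceil\frac{k\max(e,2)}{2}\Big\rceil\leq k\Big(\frac e2+2\Big).
\end{equation}
Conversely, for $e\geq 2$ there is a $\theta$ with $v=k+\lceil ke/2\rceil$ whose
isotropic subspaces have dimension at most $k$. Note that
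$$m(a)=a+\Big\lceil\frac12\Big\lfloor\frac{a^2}{4}\Big\rfloor\Big\rceil\geq
a+\frac{a^2-1}{8}.$$
So for $a\geq4$ the choice $e=\lfloor a/2\rfloor$, $k=a-e$ gives a Lie algebra
$V_\theta$ of dimension $m(a)$ with $\alpha(V_\theta)\leq a$. This and the first
assertion of the next lemma are known (\cite{mil2}).

\begin{lem}\label{lem_gap}
Let $a\geq 8$, and let $X$ be a Lie algebra of class at most $2$ with
$\alpha(X)\leq a$. Then $\dim X\leq m(a)$. If $X$ has a central component of
dimension $g$, then
$$\dim X\leq m(a)+1-ga/8.$$
\end{lem}

\begin{pf}
Set $e=\dim X^2$ and $k=a-\dim C(X)$. The isotropic subspaces of $X/C(X)$ have
dimension at most $k$, and $k+e\leq a-g$. Here we allow $g=0$.

If $e\geq2$, then (\ref{eq_bgh}) gives $\dim X\leq a+\lceil ke/2\rceil$, which
is at most $m(a)$. Since $0\leq g\leq a$ we also have
$ke\leq(a-g)^2/4\leq(a^2-ga)/4$, and the second bound follows.

If $e\leq1$, then (\ref{eq_bgh}) gives $\dim X\leq a+k\leq 2a-g$. Now
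$2a\leq m(a)$, because $a\geq8$. The inequality $2a-g\leq m(a)+1-ga/8$ is linear
in $g$, and it holds for $g=0$ and for $g=a$.
\end{pf}

\section{Notation and useful facts}\label{sec_facts}

Let $D$ be a nilpotent endomorphism of a vector space $E$, and choose a Jordan
basis. To the vectors $x,Dx,\ldots,D^rx$ of a block of size $r+1$ we give the
weights $-r,-r+2,\ldots,r$. Let $E_{\geq i}$ be the span of the basis vectors
of weight at least $i$. This is the monodromy filtration. It does not depend on
the basis, it is preserved by linear maps that commute with $D$, and in
characteristic $0$ it is compatible with tensor products (see \cite{deligne},
1.6). So if $D$ acts nilpotently on $V$ and $Z$ and satisfies (\ref{eq_inv}),
then
\begin{equation}\label{eq_wt}
\theta(V_{\geq i},V_{\geq j})\subset Z_{\geq i+j}.
\end{equation}
For $i\geq0$, the dimension of $\ker D\cap E_{\geq i}$ is the number of blocks
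of size greater than $i$. Furthermore, $E_{\geq0}$ has codimension
$\dim E_{\geq1}$, and
\begin{equation}\label{eq_rank}
\dim E_{\geq1}\leq\rk D\leq2\dim E_{\geq1}.
\end{equation}

The following lemma is a standard fact about spaces of matrices of bounded rank.

\begin{lem}\label{lem_bil}
Let $\varphi:A\times B\to E$ be bilinear. Suppose that
$\dim\varphi(x,B)\leq b$ and $\dim\varphi(A,y)\leq b$ for all $x\in A$,
$y\in B$. Then the values of $\varphi$ span a space of dimension at most
$b^2+b$.
\end{lem}

\begin{pf}
Choose $x_0$ such that $\varphi(x_0,\cdot)$ has maximal rank. Let $B_0$ be its
kernel, and let $y_1,\ldots,y_r$ span a complement, with $r\leq b$. For $x\in A$
and $y\in B_0$ we have $\varphi(x,y)\in\varphi(x_0,B)$, since otherwise
$\varphi(x_0+\tau x,\cdot)$ would have larger rank for almost all $\tau\in F$.
So all values lie in $\varphi(x_0,B)+\sum_i\varphi(A,y_i)$.
\end{pf}

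We also need isotropic subspaces that are invariant under a nilpotent
endomorphism. The proof follows the Chern class method of \cite{bgh}. For the
Schubert calculus we refer to \cite{fulton}, Chapter 14.

\begin{lem}\label{lem_invariant}
Let $D$ be a nilpotent endomorphism of $E$ with $d$ Jordan blocks, all of size
$5$. Let $\theta:E\times E\to F^e$ be any skew-symmetric bilinear map, and let
$e,u\geq1$. If $d\geq u+e(3u-1)$, then $E$ has a $D$-invariant isotropic
subspace of dimension $5u$.
\end{lem}

\begin{pf}
Let $T$ multiply the $j$-th vector of each Jordan block by $j$, and set
$D_\tau=D+\tau T$. The set of $\tau\in F$ for which there is a
$D_\tau$-invariant isotropic subspace of dimension $5u$ is closed, because the
Grassmannian is complete. So it suffices to treat $\tau\neq0$. Then $E$ is the
direct sum of five eigenspaces $E_j$ of $D_\tau$, each of dimension $d$. We look
for an isotropic subspace $U_1\oplus\cdots\oplus U_5$, with $U_j\subset E_j$ of
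dimension $u$.

Let $\mathcal S$ be the sum of the five tautological bundles $\mathcal S_j$ on
$\prod_j\Gr(u,E_j)$. Then $\theta$ gives a section of
$(\wedge^2\mathcal S^*)^{\oplus e}$, and we need a zero of it. So it is enough
to show that the top Chern class of this bundle is nonzero. Let $x^{(j)}$ denote
the Chern roots of $\mathcal S_j^*$. The class is $\Phi^e$, where
$$\Phi=\prod_j s_\delta(x^{(j)})\cdot\prod_{j<l}\ \prod_{q,r=1}^u
\big(x^{(j)}_q+x^{(l)}_r\big).$$
Here $s_\nu$ denotes a Schur polynomial, and $\delta=(u-1,\ldots,1,0)$.

By the dual Cauchy identity, the factor belonging to a pair $j<l$ is a sum of
products of Schur polynomials. Among its terms are $s_{(u,\ldots,u)}(x^{(j)})$
and $s_{(u,\ldots,u)}(x^{(l)})$. Assign each of the ten pairs to one of its two
members, in such a way that every index receives two pairs. Littlewood-Richardson
coefficients are nonnegative, and $s_{\nu+\nu'}$ occurs in $s_\nu s_{\nu'}$.
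Hence $\prod_js_\nu(x^{(j)})$, with $\nu=e\delta+(2eu,\ldots,2eu)$, occurs in
$\Phi^e$ with a positive coefficient.

The products of Schur polynomials whose partitions have all parts at most $d-u$
form a basis of the Chow ring, and the other products vanish there. The largest
part of $\nu$ is $e(3u-1)\leq d-u$. Therefore $\Phi^e\neq0$.
\end{pf}

\section{The extremal nilpotent Lie algebras}\label{sec_extremal}

Here we prove the first part of Theorem \ref{thmA}. Let $L$ be nilpotent, with
$\alpha(L)\leq a$ and $\dim L\geq m(a)$. By Section \ref{sec_comp} it is enough
to show that $L$ has class at most $2$ when $a$ is large. We call a quantity
{\em small} if it is at most $c(\log a)^c$ for an absolute constant $c$. We take
$a$ so large that each of the finitely many small bounds below is less than
$a/16-1$.

Let $H$ be an ideal of $L$ of class at most $2$, of the largest possible
dimension, and set $t=\dim L/H$. By Theorem \ref{thm_red},
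$$t\leq a\log(4a).$$
Let $Z=C(H)$, $V=H/Z$ and $\theta$ be as in Section \ref{sec_ext}. Put
$z=\dim Z$, $v=\dim V$ and $k=a-z$. The isotropic subspaces of $V$ have
dimension at most $k$, and
$$v\geq k+(a^2-1)/8-t .$$
By (\ref{eq_bgh}) we have $v\leq k(a/2+2)$. So $k\geq a/5$ for large $a$. As
$kz\leq a^2/4$, we also get
\begin{equation}\label{eq_v}
v\geq kz/2-t.
\end{equation}
For $D\in L$ we write $D_V$ and $D_Z$ for the nilpotent endomorphisms that it
induces on $V$ and $Z$. We start with two observations.

\begin{lem}\label{lem_faithful}
If $D_V=0$ and $D_Z=0$, then $D\in H$.
\end{lem}

\begin{pf}
These $D$ form an ideal containing $H$. If it is bigger than $H$, then it
contains an ideal $H_1=H+FD$ of $L$ with $D\notin H$. We have $H_1^2\subset Z$
and $[H_1,Z]=0$. This contradicts the choice of $H$.
\end{pf}

\begin{lem}\label{lem_test}
Let $X$ be a subalgebra of $H$ with a central component of dimension $g$.
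Suppose that $\dim H/X\leq ga/16$. Then $g\leq16(t+1)/a$. In particular $g$ is
small.
\end{lem}

\begin{pf}
By Lemma \ref{lem_gap}, $m(a)-t-ga/16\leq\dim X\leq m(a)+1-ga/8$.
\end{pf}

\subsection{The ranks on $Z$}

\begin{lem}\label{lem_rankZ}
For every $D\in L$ the rank of $D_Z$ is small.
\end{lem}

\begin{pf}
Set $r=\rk D_Z$. We bound $\rk D_V$ from both sides. By (\ref{eq_inv}),
$\theta$ maps $\ker D_V\times\ker D_V$ into $\ker D_Z$. So (\ref{eq_bgh}) gives
$v-\rk D_V\leq k((z-r)/2+2)$. With (\ref{eq_v}) this yields
\begin{equation}\label{eq_low}
\rk D_V\geq kr/2-2k-t.
\end{equation}

Let $d_i$ and $e_i$ be the numbers of Jordan blocks of size greater than $i$ of
$D_V$ and $D_Z$ respectively. Both sequences are nonincreasing, and
$$\rk D_V=\sum_{i\geq1}d_i,\qquad \sum_{i\geq1}e_{2i}\leq\frac12
\sum_{i\geq1}e_i=\frac r2.$$
By (\ref{eq_inv}) and (\ref{eq_wt}), the values of $\theta$ on
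$\ker D_V\cap V_{\geq i}$ lie in $\ker D_Z\cap Z_{\geq2i}$. So by
(\ref{eq_bgh}),
\begin{equation}\label{eq_di}
d_i\leq k(e_{2i}/2+2).
\end{equation}
We divide the indices $i\geq1$ into four sets.

\begin{enumerate}
\item $e_{2i}\geq6$. Then (\ref{eq_di}) gives $d_i\leq\frac56ke_{2i}$.

\item $1\leq e_{2i}\leq5$, $i\geq9$ and $e_{2i-16}=e_{2i}$. Write $e=e_{2i}$.
Let $E\subset V$ be spanned by the last five basis vectors of each of the $d_i$
blocks of size greater than $i$. Then $E\subset V_{\geq i-8}$, so the values of
$\theta$ on $E$ lie in $Z'=Z_{\geq2i-16}$. The space $\ker D_Z\cap Z'$ has
dimension $e$. Choose a linear map $\pi:Z'\to F^e$ that is injective on it.

Suppose that $U\subset E$ is $D$-invariant and isotropic for $\pi\theta$. By
(\ref{eq_inv}), the span of $\theta(U,U)$ is a $D$-invariant subspace of
$\ker\pi$. It meets $\ker D_Z$ trivially, so it is zero. Hence $U$ is isotropic
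for $\theta$, and $\dim U\leq k$. Now Lemma \ref{lem_invariant}, with
$u=\lfloor k/5\rfloor+1$, shows that
$$d_i<u+e(3u-1)\leq4e(k/5+1)\leq\tfrac56ke_{2i},$$
where the last step uses $k\geq120$.

\item The other $i$ with $1\leq e_{2i}\leq5$. The indices with a given value of
$e_{2i}$ form an interval, and all but the first eight of them belong to the
second set. So there are at most $40$ indices here. For each of them
$d_i\leq9k/2$, by (\ref{eq_di}).

\item $e_{2i}=0$. Let $i_0$ be the first such index. Then $Z_{\geq2i_0}=0$, so
$V_{\geq i_0}$ is isotropic by (\ref{eq_wt}). A block of size $s>i_0$
contributes $s-i_0$ to $\sum_{i\geq i_0}d_i$, and at least half of that to
$\dim V_{\geq i_0}$. Hence $\sum_{i\geq i_0}d_i\leq2k$.
\end{enumerate}

Adding up, we get $\rk D_V\leq\frac5{12}kr+182k$. Comparison with
(\ref{eq_low}) gives $r\leq12(184+t/k)$. This is small, as $k\geq a/5$.
\end{pf}

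We let $\rho$ be the maximum of the ranks of the $D_Z$.

\subsection{The ranks on $V$}

\begin{lem}\label{lem_rankV}
For every $D\in L$ the rank of $D_V$ is small.
\end{lem}

\begin{pf}
By (\ref{eq_wt}) we have $\theta(V_{\geq1},V_{\geq0})\subset Z_{\geq1}$, and by
(\ref{eq_rank}) this space has dimension at most $\rho$. Let $Y$ be a maximal
isotropic subspace of $V_{\geq1}$, and $g=\dim Y$. Since
$Y^\perp\cap V_{\geq1}=Y$, we get $\dim V_{\geq1}\leq g(\rho+1)$.

Let $X\subset H$ be the preimage of $Y^\perp\cap V_{\geq0}$. Its codimension in
$H$ is at most $\dim V_{\geq1}+g\rho\leq g(2\rho+1)$. Its centre contains the
preimage of $Y$, and $X^2\subset Z$. So $X$ has a central component of dimension
$g$. By Lemma \ref{lem_test}, $g$ is small. By (\ref{eq_rank}), so is
$\rk D_V\leq2g(\rho+1)$.
\end{pf}

We let $\sigma$ be the maximum of the ranks of the $D_V$. By (\ref{eq_inv}) we
have $\theta(Dy,V)\subset DZ+\theta(y,DV)$. Therefore
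\begin{equation}\label{eq_breadth}
\text{$Dy$ has breadth at most $\rho+\sigma$, for all $D\in L$ and $y\in V$.}
\end{equation}

\begin{lem}\label{lem_breadth}
Let $S$ be a subspace of $V$ whose elements all have br\-e\-adth at most
$b=2\rho+\sigma$. Then $\dim S$ is small.
\end{lem}

\begin{pf}
Let $Y$ be a maximal isotropic subspace of $S$, and $g=\dim Y$. Then $Y^\perp$
has codimension at most $gb$ in $V$, and $Y^\perp\cap S=Y$. So
$\dim S\leq g(b+1)$. The preimage of $Y^\perp$ in $H$ has a central component of
dimension $g$. Hence $g$ is small, by Lemma \ref{lem_test}.
\end{pf}

\subsection{The codimension of $H$}

\begin{lem}\label{lem_t}
The number $t$ is small.
\end{lem}

\begin{pf}
Set $Z_0=Z\cap C(L)$ and $g=\dim Z/Z_0$. The linear functions on $Z$ that vanish
on $Z_0$ are spanned by the $\lambda\circ D_Z$, with $\lambda\in Z^*$ and
$D\in L$. Choose a basis $\mu_1,\ldots,\mu_g$ of that form, where $\mu_i$ comes
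from $D_i\in L$. By (\ref{eq_inv}), the form $\mu_i\theta$ vanishes on the
kernel of $D_i$ in $V$. In particular it has rank at most $2\sigma$. Let $X$ be
the preimage in $H$ of the intersection of these kernels. Then
$\dim H/X\leq g\sigma$, while $X^2\subset Z_0$ and $Z\subset C(X)$. So $g$ is
small, by Lemma \ref{lem_test}.

Next let $W\subset V$ be spanned by all $Dy$. For fixed $y$, the space
$\{Dy\mid D\in L\}$ has small dimension, by (\ref{eq_breadth}) and Lemma
\ref{lem_breadth}. For fixed $D$, the space $DV$ has dimension at most $\sigma$.
So $\dim W$ is small, by Lemma \ref{lem_bil}. As $W$ has a basis of elements
of breadth at most $\rho+\sigma$, the codimension of $W^\perp$ is small too. Let
$V_0$ be the intersection of $W^\perp$ with the radicals of the $\mu_i\theta$.
It has small codimension. For $y\in V_0$, $y'\in V$ and $D\in L$ we have
$\theta(y,y')\in Z_0$, and so
$$\theta(Dy,y')=D\theta(y,y')-\theta(y,Dy')=0.$$
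Since $V^\perp=0$, this shows that $L$ annihilates $V_0$.

Let $M$ be the kernel of the action of $L$ on $V\oplus Z/Z_0$. It is an ideal,
and $L/M$ embeds in $\Hom(V/V_0,W)\oplus\End(Z/Z_0)$. So $\dim L/M$ is small.
Let $D,D'\in M$. Then $[D,D']$ acts as zero on $V$ and on $Z$, so it lies in
$H$ by Lemma \ref{lem_faithful}. Moreover, since $[M,H]\subset Z$,
$$[[D,D'],H]\subset[D,Z]+[D',Z].$$
Hence the image of $[D,D']$ in $V$ has breadth at most $2\rho$. By Lemma
\ref{lem_breadth}, the image of $[D,M]$ in $V$ has small dimension for every
$D\in M$. By Lemma \ref{lem_bil}, the same holds for the image of $M^2$. It
follows that $\dim(M^2+Z_0)/Z_0$ is small.

Finally we apply Lemma \ref{lem_lower} with $N=M$, $j=2$ and $C=Z_0$. It gives
an ideal of $L$ of class at most $2$ and of small codimension. By the choice of
$H$, this codimension is at least $t$.
\end{pf}

\subsection{The class}

We now have $16(t+1)/a<1$. So by Lemma \ref{lem_test}, no subalgebra of
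codimension at most $a/16$ in $H$ has a nonzero central component.

Suppose that $D_Z\neq0$ for some $D\in L$, and let $X\subset H$ be the preimage
of $\ker D_V$. It has codimension at most $\sigma$. By (\ref{eq_inv}),
$X^2\subset\ker D_Z$, which is properly contained in $Z\subset C(X)$. So $X$ has
a nonzero central component, a contradiction.

Suppose that $x=Dy\neq0$ for some $D\in L$ and $y\in V$, and let $X\subset H$ be
the preimage of $x^\perp$. By (\ref{eq_breadth}) it has codimension at most
$\rho+\sigma$. Its centre is bigger than $Z$, while $X^2\subset Z$. This is
again a contradiction.

So $L$ acts trivially on $V$ and on $Z$, and $L=H$ by Lemma
\ref{lem_faithful}. This proves the first part of Theorem \ref{thmA}.

\section{Lie algebras that are not nilpotent}\label{sec_general}

\begin{lem}\label{lem_nil}
A Lie algebra $L$ with $\alpha(L)\leq a$ has a nilpotent subalgebra of
codimension at most $8a$.
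\end{lem}

\begin{pf}
Write $L=S\ltimes R$, with $S$ semisimple and $R$ solvable. A.~I. Mal'cev
(\cite{malcev}) computed $\alpha$ for the simple Lie algebras. By his table,
each of them has an abelian subalgebra of at least one seventh of its dimension.
(The worst case is $E_8$, with $36$ out of $248$.) Hence $\dim S\leq7a$.

Let $A$ be a maximal abelian ideal of $R$. By Lie's theorem, every nonzero ideal
of $R/A$ contains a $1$-dimensional one. So $A$ is its own centraliser in $R$.
Again by Lie's theorem, $R/A$ acts faithfully on $A$ by upper triangular
matrices. The elements of $R$ that act with zero diagonal form a nilpotent
subalgebra, of codimension at most $\dim A\leq a$ in $R$.
\end{pf}

Let $\dim L=n>m(a_0)+8a_0$, and $a=\alpha(L)$. By Lemma \ref{lem_nil} and the
first part of Theorem \ref{thmA} we get $a>a_0$, and
$$n\leq m(a)+8a\leq(a+36)^2/8.$$
So $a\geq\sqrt{8n}-36$. On the other hand, for $a=\lfloor\sqrt{8n}\rfloor$ we
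have $m(a)\geq(a+1)^2/8>n$. So the algebra of dimension $m(a)$ from Section
\ref{sec_comp} has an $n$-dimensional subalgebra, and this has
$\alpha\leq\sqrt{8n}$. The proof of Theorem \ref{thmA} is complete.

\section{Example}\label{sec_exa}

We show that the coefficient $2$ in Theorem \ref{thmB} is attained over
$F=\Q(\tau)$. Fix $z\geq1$. Let $Z=\Q(x)$ with $x^z=\tau$, and let $V=Z^z$. Over
$F$ these have dimensions $z$ and $z^2$. Let $\partial:Z\to Z$ be the $F$-linear
map with $\partial x^i=ix^i$ for $0\leq i<z$, and set
$$\theta(f,g)=\sum_{s=1}^z(f_s\,\partial g_s-g_s\,\partial f_s).$$

Let $\mathcal O$ be the localisation of $\Q[x]$ at $(x)$. It is free of rank $z$
over the localisation of $\Q[\tau]$ at $(\tau)$. Let $U\subset V$ be an
$F$-subspace. For $0\leq i<z$ let $U_i\subset\Q^z$ consist of the coefficients
of $x^i$ in the elements of $U\cap x^i\mathcal O^z$. The $U_i$ are the
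successive quotients of a filtration of $\Lambda/\tau\Lambda$, where
$\Lambda=U\cap\mathcal O^z$. Hence $\dim_FU=\sum_i\dim_\Q U_i$.

Suppose that $f$ yields $c\in U_i$ and $g$ yields $c'\in U_j$. Then the
coefficient of $x^{i+j}$ in $\theta(f,g)$ is $(j-i)\sum_sc_sc'_s$. So if $U$ is
isotropic, the $U_i$ are pairwise orthogonal for the standard positive definite
form on $\Q^z$, and $\dim_FU\leq z$. Therefore $V_\theta$ has dimension
$n=z^2+z$, and $\alpha(V_\theta)\leq2z\leq2\sqrt n$.

\section{Comments}\label{sec_comm}

We have not computed a value of $a_0$, but some lower bound on $a$ is needed.
For instance, the algebra $L_{6,14}$ of \cite{degraaf} has dimension $6$, class
$5$ and $\alpha=3$, whereas $m(3)=4$. For Lie algebras that need not be
nilpotent, we determine the maximal dimension only up to an error of $8a$.

Through the Mal'cev correspondence, Theorem \ref{thmB} over $\Q$ also applies
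to finitely generated torsion-free nilpotent groups. Such a group of Hirsch
length $n$ has an abelian subgroup of rank at least $2\sqrt n-\log n-8$.

For finite $p$-groups, Theorem \ref{thm_red} shows that the optimal coefficient
of $\sqrt n$ is decided by the groups of class $2$. Theorem \ref{thm_bgh} does
not settle that case, because the isotropic subspaces it provides need not be
defined over the prime field. By Section \ref{sec_exa}, any improvement of the
coefficient $2$ would have to use properties of finite fields.

\begin{thebibliography}{10}

\bibitem{bgh}
J.~Buhler, R.~Gupta, and J.~Harris.
\newblock Isotropic subspaces for skewforms and maximal abelian subgroups of
$p$-groups.
\newblock {\em J. Algebra}, 108:269--279, 1987.

\bibitem{degraaf}
W.~A. de~Graaf.
\newblock Classification of $6$-dimensional nilpotent {L}ie algebras over fields
of characteristic not $2$.
\newblock {\em J. Algebra}, 309:640--653, 2007.

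\bibitem{deligne}
P.~Deligne.
\newblock La conjecture de {W}eil. {II}.
\newblock {\em Publ. Math. Inst. Hautes \'Etudes Sci.}, 52:137--252, 1980.

\bibitem{fulton}
W.~Fulton.
\newblock {\em Intersection Theory}.
\newblock Springer-Verlag, Berlin, second edition, 1998.

\bibitem{gsk}
J.~Gonz\'alez-S\'anchez and B.~Klopsch.
\newblock On $w$-maximal groups.
\newblock {\em J. Algebra}, 328:155--166, 2011.

\bibitem{huppert}
B.~Huppert.
\newblock {\em Endliche Gruppen I}.
\newblock Springer-Verlag, Berlin, 1967.

\bibitem{malcev}
A.~I. Mal'cev.
\newblock Commutative subalgebras of semi-simple {L}ie algebras.
\newblock {\em Izv. Akad. Nauk SSSR Ser. Mat.}, 9:291--300, 1945.

\bibitem{mil1}
M.~V. Milentyeva.
\newblock On the dimensions of commutative subalgebras and subgroups.
\newblock {\em J. Math. Sci.}, 149:1135--1145, 2008.

\bibitem{mil2}
M.~V. Milentyeva.
\newblock On the dimensions of commutative subalgebras and subgroups of
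nilpotent algebras and {L}ie groups of class $2$.
\newblock {\em Comm. Algebra}, 35:1141--1154, 2007.

\bibitem{olsh}
A.~Yu. Ol'shanskii.
\newblock The number of generators and orders of abelian subgroups of finite
$p$-groups.
\newblock {\em Math. Notes}, 23:183--185, 1978.

\bibitem{skjelsund}
T.~Skjelbred and T.~Sund.
\newblock Sur la classification des alg\`ebres de {L}ie nilpotentes.
\newblock {\em C. R. Acad. Sci. Paris S\'er. A-B}, 286(5), 1978.

\end{thebibliography}
\end{document}
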